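\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{hyperref}

\DeclareMathOperator{\Vol}{Volume}
\DeclareMathOperator{\Var}{Var}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tO}{\widetilde{O}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}

\title{Klee's Measure Problem Beyond\\the $1/\eps^2$ and $n^{d/2}$ Barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Klee's measure problem asks for the volume of the union of $n$ axis-aligned boxes in $\R^d$, where $d$ is constant. It can be $(1+\eps)$-approximated in time $\tO(n+\eps^{-2})$ [Bringmann, Larsen, Nusser, Rotenberg, Wang '25] and solved exactly in time $O(n^{d/2})$ for $d\ge3$ [Chan '13]. We improve both bounds by polynomial factors.

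First, for every $d\ge3$ we give a $(1+\eps)$-approximation in time $\tO(n+n^{c}\eps^{-2(1-c)})$, where $c=c_d>0$. In three dimensions the time is $n+n^{1/4}\eps^{-3/2}$ up to subpolynomial factors. The algorithm arranges its samples in product grids and counts the covered samples with the recent fast hyperclique algorithms.

Second, there is an absolute constant $\gamma>0$ such that, for all sufficiently large $d$, the exact volume can be computed in time $O(n^{(1/2-\gamma)d})$. This rests on a new algorithm for summing many outer products of three vectors.
\end{abstract}

\section{Introduction}
In \emph{Klee's measure problem}~\cite{Klee} we are given the corner coordinates of axis-aligned boxes $O_1,\dots,O_n\subset\R^d$, and we seek the volume $V$ of their union. Throughout, $d$ is a constant and $\tO$ hides factors $\log^{O(1)}(n/\eps)$.

For $d\le2$ the problem takes $O(n\log n)$ time~\cite{Bentley}. For $d\ge3$, Overmars and Yap~\cite{OY} solved it in time $O(n^{d/2}\log n)$, and Chan~\cite{Chan13} removed the logarithm. Lowering the exponent would give a faster algorithm for $d$-clique~\cite{Chan10}. Fast matrix multiplication does speed up clique detection, but no way to transfer the speed-up to boxes was known.

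For approximation, the estimator of Karp, Luby and Madras~\cite{KLM} takes time $O(n/\eps^2)$. Bringmann, Larsen, Nusser, Rotenberg and Wang~\cite{BLNRW} proved this optimal for objects that are accessed only through volume, sampling and containment queries. For explicitly given boxes they achieved time $O((n+\eps^{-2})\log^{2d+1}n)$. To our knowledge, the best bound for a $(1+\eps)$-approximation has since been
\[
 \tO\big(\min\{n+\eps^{-2},\ n^{d/2}\}\big).
\]
The term $\eps^{-2}$ is the number of independent samples that an estimate needs. Must an algorithm really spend time on each of them? And is $d/2$ the right exponent?

\subsection{Our contribution}

\subsubsection*{Faster approximation in every dimension}
We answer the first question negatively. Let $\omega$ be the exponent of matrix multiplication; it is now known that $\omega\le9/4$~\cite{Omega}.

\begin{theorem}\label{thm:apx}
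For every $d\ge3$ there are a constant $c=c_d>0$ and an algorithm that, with probability at least $0.9$, computes a $(1+\eps)$-approximation for Klee's measure problem in time
\[
 \tO\big(n+n^{c}\,\eps^{-2(1-c)}\big).
\]
For $d=3$ one can take any positive $c<1-\omega/3$, and in particular any positive $c<1/4$.
\end{theorem}

When $\eps^{-2}\le n$, the bound of~\cite{BLNRW} is already near-linear. Otherwise Theorem~\ref{thm:apx} divides it by $(\eps^{-2}/n)^c$, up to logarithmic factors. For example, if $d=3$ and $\eps=n^{-3/4}$, then both earlier algorithms need time about $n^{3/2}$, and ours needs $n^{11/8+o(1)}$.

\subsubsection*{Faster exact computation in high dimensions}
For very small $\eps$ the competitor is the exact algorithm. We improve it as well when $d$ is large.

\begin{theorem}\label{thm:exact}
There are constants $\gamma>0$ and $d_0$ such that, for every $d\ge d_0$, a deterministic algorithm solves Klee's measure problem exactly in time $O(n^{(1/2-\gamma)d})$.
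\end{theorem}

Thus for $d\ge d_0$ and any fixed $\delta>0$, the previous bound is improved by a polynomial factor on the whole range $\eps\le n^{-1/2-\delta}$.

One would like an exact algorithm with exponent below $d/2$ for \emph{every} $d\ge3$. We do not achieve this. Our $d_0$ is enormous, our $\gamma$ is tiny, and the exact problem remains open in small dimensions. We also do not claim that the exponents in Theorem~\ref{thm:apx} are optimal.

\subsection{Related work}
K\"unnemann~\cite{Kun} and Gorbachev and K\"unnemann~\cite{GK} proved lower bounds for the exact problem under the hyperclique hypothesis. That hypothesis was recently refuted by Alman, Li, Pant, Pratt and Williams~\cite{ALPPW}, by Fischer~\cite{Fischer}, and in the $3$-uniform case by Chan, Itakura, Ma and Yu~\cite{CIMY}. Theorem~\ref{thm:apx} uses their counting algorithms as a black box; for $d=3$, matrix multiplication suffices.

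We do not know how to deduce Theorem~\ref{thm:exact} from those results. Its proof does borrow the central idea of~\cite{ALPPW,Fischer}, namely to add and subtract a term in which two indices are swapped, and then to evaluate the parts in different orders. We replace the swap by a group of permutations obtained from an error-correcting code. The geometric part is a variant of the partition of~\cite{OY}.

Our estimator is a randomized version of Smolyak's sparse grid construction~\cite{Smolyak}, which is well studied in numerical integration~\cite{GW,HNT}. Matrix multiplication has been combined with sampling for approximate triangle counting~\cite{Tetek}, with the aim of improving the dependence on the number of triangles. Recent work on union volume estimation treats the dynamic and streaming settings~\cite{BBCW}.

\section{Technical overview}

\subsection{The approximation algorithm}
Independent samples have no structure that an algorithm could exploit. A product grid has plenty of structure, but its points are so correlated that the variance is too large. A signed combination of polylogarithmically many product grids, one for each aspect ratio, has both advantages: it has the variance of independent sampling up to logarithmic factors. This reduces the problem to counting \emph{exactly} the lattice points in a union of boxes, where the answer is $N=\tO(\eps^{-2})$ in expectation.

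To count in time sublinear in $N$, tile the lattice with cubes of side $b$. Most cubes contain no corner of a box. Every box that meets such a cube spans it in some direction, so inside the cube its indicator ignores one coordinate. Counting covered points is then a hyperclique problem, which can be solved polynomially faster than by enumeration.

\subsection{The exact algorithm}
We partition space into about $(n/\mu)^{d/2}$ cells. In each cell, all but $O(\mu)$ boxes act as slabs. The uncovered volume of a cell is a multilinear form, determined by the $O(\mu)$ remaining boxes and evaluated at vectors of dimension $O(\mu)$ that describe the slabs. At a small extra cost, we arrange that very many cells share the same form.

To evaluate one form on many inputs, we can split its arguments into two halves and use a rectangular matrix product. This costs about $\mu^{d/2}$ per cell, which merely ties with the known bound. We break the tie by splitting the arguments into two large parts and one small part. We show that the small part can be merged into the large ones at much less than its apparent cost.

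\section{Approximation algorithm for Klee's measure problem}

\subsection{Preliminaries}
We use a real RAM with unit-cost floor, integer logarithm and powers of two, and with access to random integers. Write $[N]=\{0,\dots,N-1\}$.

A \emph{lattice instance} consists of $n$ products of integer intervals inside $[2^h]^d$, and its \emph{volume} is the number of points covered. We will always have $h=O(\log(n/\eps))$. An interval $[a2^i,(a+1)2^i)$ with integers $a,i\ge0$ is \emph{dyadic}, and so is a product of such intervals.

\begin{observation}\label{obs:dyadic}
Given a lattice instance of volume $N$, we can compute in time $\tO(n)$ a family $\cD$ of $\tO(n)$ distinct dyadic boxes with the same union. Their total size $W$ satisfies $N\le W\le(h+1)^dN$. In particular, the covered points can be listed in time $\tO(n+N)$.
\end{observation}
\begin{proof}
Split each side into $O(h)$ dyadic intervals, form the products, and remove duplicates. A point lies in only $(h+1)^d$ dyadic subboxes of $[2^h]^d$.
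\end{proof}

The \emph{hyperclique count} of sets $R_1,\dots,R_k\subseteq[b]^{k-1}$ is the number of $x\in[b]^k$ such that, for every $i$, deleting the $i$-th coordinate of $x$ gives an element of $R_i$.

\begin{lemma}[{\cite[Theorem 2]{ALPPW}}, \cite{Fischer}]\label{lem:dense}
For every $k\ge3$ there is $\lambda_k\in[k-1,k)$ such that the hyperclique count can be computed in time $O(b^{\lambda_k})$.
\end{lemma}
For $k=3$ this is triangle counting, and any $\lambda_3\in(\omega,3)$ works. A sparse version follows by a standard case distinction; see~\cite{ALPPW} for a related bound.

\begin{lemma}\label{lem:sparse}
For every $k\ge2$ there is $\kappa_k\in[0,1)$ such that the hyperclique count of sets of total size $m$ can be computed in time $\tO(mb^{\kappa_k})$.
\end{lemma}
\begin{proof}
For $k=2$ the count is $|R_1||R_2|$. For $k\ge3$ put $\kappa_k=\lambda_k/k$. The join algorithm of~\cite{NPRR} lists all counted tuples in time $\tO(m^{k/(k-1)})$, which suffices if $m\le b^{(k-1)\kappa_k}$. Otherwise $b^{\lambda_k}\le mb^{\kappa_k}$, and we use Lemma~\ref{lem:dense}.
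\end{proof}

\subsection{Reducing to lattice instances}
The input coordinates may have unbounded spread. To remove it, we use the observation from~\cite{BLNRW} that boxes of very different shapes barely intersect.

\begin{lemma}\label{lem:lattice}
In time $\tO(n)$ we can compute a number $s>0$ and two lattice instances with $O(n)$ boxes and $h=O(\log(n/\eps))$, whose volumes $V^+,V^-$ satisfy $sV^\pm=O(V)$ and $|s(V^+-V^-)-V|\le\eps V/2$.
\end{lemma}
\begin{proof}
Drop boxes of volume zero, and rescale so that the largest volume is $1$. Then $V\ge1$. Let $Q=\Theta(n^2/\eps)$ be a power of two, with a sufficiently large implied constant. A box has \emph{class} $q\in\Z^d$ if its $k$-th side length lies in $[Q^{q_k},Q^{q_k+1})$ for each $k$. Classes $q,q'$ are \emph{adjacent} if $\|q-q'\|_\infty\le1$. Two boxes from non-adjacent classes differ in some side by a factor of at least $Q$, so their intersection has volume at most $1/Q$.

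Order the nonempty classes. Let $U_q$ be the union of class $q$, and let $N_q$ be the union of the earlier classes adjacent to $q$. If $N_q$ included all earlier classes, the sum below would equal $V$. Hence
\[
 \Big|\sum_q\big(\Vol(U_q\cup N_q)-\Vol(N_q)\big)-V\Big|\le n^2/Q.
\]
Distinct classes that agree modulo $2$ are non-adjacent, so $\sum_q\Vol(U_q)\le2^d(V+n^2/Q)=O(V)$. Each class occurs in at most $3^d$ of the sets $U_q\cup N_q$. So these subinstances have $O(n)$ boxes and volume $O(V)$ in total, and the same holds for the subinstances $N_q$.

In the two subinstances for $q$, scale each axis $k<d$ by $Q^{-q_k}$ and the last axis by $Q^{q_1+\dots+q_{d-1}}$. This preserves volume. Since class $q$ contains a box of volume at most $1$, we have $\sum_kq_k\le0$, so all sides now have length at most $Q^2$. Along each axis, contract the gaps between the projections of the boxes. Place the subinstances $U_q\cup N_q$ side by side to form one instance, and the subinstances $N_q$ to form another. All coordinates now lie in $[0,O(nQ^2)]$.

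Finally, round the coordinates to multiples of $Q^{-2d}$. Each box changes by a set of volume $O(Q^{-2})$. The total error is $O(n^2/Q)$, which is at most $\eps V/2$ by the choice of $Q$. Identifying grid cells with lattice points finishes the proof.
\end{proof}

It therefore suffices to approximate the volume of a lattice instance with failure probability at most $0.05$, after dividing $\eps$ by a constant. For the rest of this section, $V$ denotes that volume.

\subsection{Sampling on product grids}
Let $\Omega=[2^{h_1}]\times\dots\times[2^{h_d}]$ with all $h_k\le h$, and let $f\colon\Omega\to\R$. For each axis $k$ and each $0\le i\le h_k$, let $X_{k,i}$ contain one uniformly random point from every dyadic interval of length $2^i$ in $[2^{h_k}]$. All these choices are independent.

For $j\in\Z^d$ with $0\le j_k\le h_k$, put $|j|=\sum_kj_k$ and $X_j=X_{1,j_1}\times\dots\times X_{d,j_d}$. Define
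\[
 T_j=2^{|j|}\sum_{x\in X_j}f(x),\qquad
 \Delta_j=\sum_{e\in\{0,1\}^d}(-1)^{|e|}T_{j+e},\qquad
 Y_\ell=\sum_{|j|\ge\ell}\Delta_j,
\]
where $T_{j+e}=0$ if $j+e$ is out of range. Note that $Y_\ell$ only involves the grids $X_j$ with $|j|\ge\ell$.

\begin{lemma}\label{lem:grid}
We have $Y_0=\sum_xf(x)$. For $0\le\ell\le\sum_kh_k$, the estimator $Y_\ell$ has mean $\sum_xf(x)$ and variance at most $3^d(h+1)^{2d}\,2^\ell\sum_xf(x)^2$.
\end{lemma}
\begin{proof}
The sum of all $\Delta_j$ telescopes to $T_0=\sum_xf(x)$. So the error of $Y_\ell$ is $-\sum_{|j|<\ell}\Delta_j$.

For a function $\varphi$ on axis $k$, let $S_i\varphi=2^i\sum_{x\in X_{k,i}}\varphi(x)$, and let $S_{h_k+1}=0$. An interval $I$ contributes an independent term with mean $\sum_{x\in I}\varphi(x)$ and second moment $2^i\sum_{x\in I}\varphi(x)^2$. Hence $(S_i-S_{i+1})\varphi$ has mean zero for $i<h_k$. Its second moment is at most $3\cdot2^i\sum_x\varphi(x)^2$ for all $i\le h_k$, where for $i=h_k$ we use that there is only one interval.

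We obtain $\Delta_j$ by applying $S_{j_k}-S_{j_k+1}$ to $f$ along each axis $k$. The axes are independent. So $\E\Delta_j=0$ unless $j=(h_1,\dots,h_d)$, and this index does not occur in the error. Conditioning on one axis after another gives $\E\Delta_j^2\le3^d2^{|j|}\sum_xf(x)^2$. The error has at most $(h+1)^d$ terms, so the triangle inequality in $L^2$ gives the variance bound.
\end{proof}

\begin{observation}\label{obs:index}
Let $f$ be the indicator of a union of $n$ lattice boxes. In time $\tO(n)$ we can express $\sum_{x\in X_j}f(x)$ as the volume of a lattice instance with at most $n$ boxes, inside a grid of $|\Omega|/2^{|j|}$ points.
\end{observation}
\begin{proof}
Number the points of each $X_{k,j_k}$ in order. A side of a box contains an interval of these numbers, which is determined by the samples in the dyadic intervals that hold its two endpoints. We draw samples only when they are needed, and store them for later use.
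\end{proof}

\subsection{Counting covered points}
A \emph{corner} of a lattice box is a point of the box that is extreme in every coordinate. A box \emph{spans} another box $R$ in direction $k$ if its $k$-th side contains that of $R$.

\begin{observation}\label{obs:span}
If a box meets $R$ and has no corner in $R$, then it spans $R$ in some direction.
\end{observation}
\begin{proof}
Otherwise each of its sides has an endpoint in the corresponding side of $R$. These endpoints form a corner in $R$.
\end{proof}

\begin{lemma}\label{lem:cube}
After $\tO(n)$ preprocessing, we can count the covered points in a cube of side $b$ in time $\tO((1+v)\,b^{\lambda_d})$, given the $v$ corners that lie in the cube.
\end{lemma}
\begin{proof}
Cut the cube along the first axis into $O(1+v)$ pieces, each of which has thickness one or contains no corner. Every box that meets a piece spans it in some direction. So a point is covered if and only if one of the $d$ axis-parallel segments that cross the piece through this point lies in a single box.

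A piece has $O(b^{d-1})$ such segments. Each can be tested in time $\tO(1)$ with a $2d$-dimensional range tree on the coordinates of the boxes. Let $R_k$ consist of the segments in direction $k$ that lie in no single box. The number of uncovered points is the hyperclique count of $R_1,\dots,R_d$, so Lemma~\ref{lem:dense} applies.
\end{proof}

\begin{lemma}\label{lem:count}
For every $d\ge3$ there is $c\in(0,1)$ such that the volume $N$ of a lattice instance can be computed exactly in time $\tO(n+n^cN^{1-c})$.
\end{lemma}
\begin{proof}
Put $\lambda=\lambda_d$ and $\kappa=\max_{2\le k\le d}\kappa_k$. Compute $W$ from Observation~\ref{obs:dyadic}, and assume $W>0$. Tile the lattice with cubes of side $b=\lceil(W/n)^{1/(\lambda+1-\kappa)}\rceil$. There are $O(n)$ corners, so Lemma~\ref{lem:cube} handles all cubes that contain a corner in total time $\tO(nb^\lambda)$.

A \emph{$k$-rod} is a segment of $b$ points that crosses a cube in direction $k$ and lies in a single box. The $k$-rods are disjoint and covered, so there are at most $N/b$ of them. After contracting axis $k$ by the factor $b$, they are the covered points of a lattice instance with at most $n$ boxes. By Observation~\ref{obs:dyadic}, we can list all rods and sort them by cube in time $\tO(n+N/b)$.

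Consider a cube that has $m\ge1$ rods and no corner. By Observation~\ref{obs:span}, its covered points are exactly the points on its rods. By inclusion--exclusion, it suffices to count, for each nonempty set $I$ of directions, the points that lie on a $k$-rod for every $k\in I$. This is immediate for $|I|=1$. For $|I|\ge2$, group the rods with directions in $I$ by their coordinates outside $I$. Each group gives a hyperclique count in dimension $|I|$. By Lemma~\ref{lem:sparse}, the cube takes time $\tO(mb^\kappa)$.

The total time is $\tO(nb^\lambda+Nb^{\kappa-1})$. This is the claimed bound with $c=(1-\kappa)/(\lambda+1-\kappa)$.
\end{proof}

\begin{algorithm}[ht]
\caption{Approximating the volume of a lattice instance}\label{alg:apx}
\begin{enumerate}
\item Compute $W$ by Observation~\ref{obs:dyadic}. If $W=0$, output $0$.
\item Set $\eta=\eps/(h+2)^a$ for a large constant $a$, and $\ell=\max\{0,\lfloor\log_2(\eta^2W)\rfloor\}$.
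\item For every $j$ with $|j|\ge\ell$, count the covered points of $X_j$ by Observation~\ref{obs:index} and Lemma~\ref{lem:count}.
\item Output $Y_\ell$ for the indicator $f$ of the union.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:apx} for general $d$]
Run Algorithm~\ref{alg:apx}. If $\ell=0$, its output is exact. Otherwise $2^\ell\le\eta^2(h+1)^dV\le V$, so $\ell\le dh$ and Lemma~\ref{lem:grid} applies. The variance is at most $3^d(h+1)^{3d}\eta^2V^2\le\eps^2V^2/100$. By Chebyshev's inequality, the error exceeds $\eps V$ with probability at most $0.01$.

Step 3 treats $\tO(1)$ grids. Each has $V/2^{|j|}\le2/\eta^2$ covered points in expectation. By Lemma~\ref{lem:count} and concavity, the expected time is $\tO(n+n^c\eps^{-2(1-c)})$. Aborting after $100$ times this bound adds at most $0.01$ to the failure probability.
\end{proof}

\subsection{Three dimensions}
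Lemma~\ref{lem:count} loses efficiency on cubes with few rods. For $d=3$ we avoid it by confining the samples to small grids. Fix $\lambda=\lambda_3\in(\omega,3)$ and put $c=1-\lambda/3$.

\begin{lemma}\label{lem:3d}
The volume of $n$ lattice boxes inside a three-dimensional grid of $s$ points can be computed in time $\tO(n+n^cs^{1-c})$.
\end{lemma}
\begin{proof}
Let $b=\lceil(s/n)^{1/3}\rceil$. If some side of the grid is shorter than $b$, solve fewer than $b$ planar instances, each in time $O(n\log n)$~\cite{Bentley}. Otherwise the grid is covered by $O(n)$ cubes of side $b$, and we apply Lemma~\ref{lem:cube} to all of them. In both cases the time is $\tO(nb^\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apx} for $d=3$]
Compute $\cD$ and $W$ by Observation~\ref{obs:dyadic}. We call the boxes of $\cD$ \emph{members}. For $t\in\Z^3$, let $f_t$ be the indicator of the union of those members whose $k$-th side is at most $2^{t_k}$ for every $k$. For $t\in\{0,\dots,h\}^3$, put
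\[
 D_t=\sum_{e\in\{0,1\}^3}(-1)^{|e|}f_{t-e}.
\]
The $D_t$ add up to the indicator of the whole union. Suppose that $D_t$ is nonzero at a point, and let $J$ be the dyadic box with sides $2^{t_1},2^{t_2},2^{t_3}$ around it. Then, for each $k$, the point lies in a member inside $J$ that spans $J$ in direction $k$. Otherwise the terms with $e_k=0$ and $e_k=1$ would cancel.

Let $J$ range over all dyadic boxes that contain a member. Write $n_J$ for the number of members inside $J$ and $w_J$ for their total size. A member lies in at most $(h+1)^3$ such boxes, so $\sum_Jn_J=\tO(n)$ and $\sum_Jw_J=\tO(W)$. We estimate the sum of $D_t$ over each $J$, where $t$ is the shape of $J$. These sums add up to $V$, and each depends only on the members inside $J$.

Fix $J=J_1\times J_2\times J_3$. For $x\in J_1$ define
\[
 \rho(x)=\frac{w_J}{|J_1|}+\sum_{O\in\cD,\ O\subseteq J}\big|O\cap(\{x\}\times J_2\times J_3)\big|.
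\]
This step function has $O(n_J)$ pieces and sums to $2w_J$. Split $J_1$ into $O(h)$ sets $X=\{x:\theta\le\rho(x)<2\theta\}$, where $\theta$ is a power of two. Then $|X|\theta\le2w_J$.

If $x\in X$ and $D_t(x,y,z)\ne0$, then $\{x\}\times\{y\}\times J_3$ lies in a member inside $J$. This leaves at most $2\theta/|J_3|$ choices for $y$, and likewise $2\theta/|J_2|$ choices for $z$. Hence, on $\Omega=X\times J_2\times J_3$,
\begin{equation}\label{eq:support}
 |\Omega|\sum_{p\in\Omega}D_t(p)^2=O(|X|^2\theta^2)=O(w_J^2).
\end{equation}

Number $X$ consecutively, which keeps boxes boxes, and pad it with uncovered points to a power of two. Let $s_J=\lceil w_J/(\eta^2W)\rceil$, with $\eta$ as in Algorithm~\ref{alg:apx}. Apply Lemma~\ref{lem:grid} to $D_t$ on $\Omega$, using the least $\ell\ge0$ with $|\Omega|/2^\ell\le s_J$. The estimate is exact if $\ell=0$. Otherwise, by~\eqref{eq:support}, its variance is $\tO(w_J^2/s_J)=\tO(\eta^2Ww_J)$.

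We use independent samples for all pairs $(J,X)$. The sum of the estimates is then unbiased and has variance $\tO(\eta^2W^2)$. This is at most $\eps^2V^2/100$ when $a$ is large, so Chebyshev's inequality gives the required accuracy.

Each grid sum of $D_t$ is a signed sum of eight volumes. By Observation~\ref{obs:index} and Lemma~\ref{lem:3d}, the box $J$ costs time $\tO(n_J+n_J^cs_J^{1-c})$. Since $\sum_Js_J=\tO(n+\eps^{-2})$, H\"older's inequality bounds the total by $\tO(n+n^c\eps^{-2(1-c)})$.
\end{proof}

\section{Exact algorithm in high dimensions}

\subsection{Preliminaries}
We need two classical results. The first is the statement $\inf_t(\omega(1,1,t)-t)=1$ on rectangular matrix multiplication, applied to blocks. It says that very thin products take almost linear time.

\begin{lemma}[\cite{LR}]\label{lem:thin}
For every $\delta>0$ there is $t$ such that, whenever $Q\ge P^t$, matrix products of the formats $P\times P\times Q$ and $P\times Q\times P$ take $O(QP^{1+\delta})$ arithmetic operations.
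\end{lemma}

\begin{lemma}[\cite{Behrend}]\label{lem:behrend}
In time polynomial in $F$ one can construct a set $\Sigma\subseteq[F]$ of size $F^{1-o(1)}$ in which $\sigma_1+\sigma_2=2\sigma_3$ implies $\sigma_1=\sigma_2=\sigma_3$.
\end{lemma}

\subsection{Summing outer products}
Our goal in this subsection is the following lemma.

\begin{lemma}\label{lem:moment}
There are absolute constants $p,C\in\mathbb N$ with the following property. Let $M$ be a power of two. Given $K$ triples of vectors $u_x,w_x\in\R^{M^p}$ and $v_x\in\R^M$, we can compute $\sum_xu_x\otimes v_x\otimes w_x$ in time $O(KM^{p+1/4}+M^C)$.
\end{lemma}

The direct method forms $u_x\otimes v_x$ and costs $M^{p+1}$ per triple. For our application, any exponent below $p+1/2$ would do. Write $M=2^m$ and fix a prime $q\ge4^{10}$. We begin with a Gilbert--Varshamov code. Let $|g|$ be the number of nonzero coordinates of $g\in\Z_q^m$.

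\begin{observation}\label{obs:code}
In time $M^{O(1)}$ we can find a subspace $G\subseteq\Z_q^m$ with $M\le|G|<qM$ such that $|g|>0.9m$ for all nonzero $g\in G$.
\end{observation}
\begin{proof}
Call $g$ \emph{light} if $|g|\le0.9m$. There are at most $2^mq^{0.9m}$ light vectors. Start with $G=\{0\}$. While $|G|<M$, fewer than $4^mq^{0.9m}\le q^m$ vectors are the sum of a light vector and an element of $G$. Pick any other vector, and replace $G$ by its span with $G$. Since scalar multiples have equal weight, no new element is light.
\end{proof}

The next lemma is the heart of the argument. It merges the vectors $v_x$ into linear combinations of the other vectors. What matters is that $P$ is not much larger than $K_0$, and that $\Gamma$ does not depend on the data.

\begin{lemma}\label{lem:merge}
In time $M^{O(1)}$ we can compute numbers $K_0\le P\le M^{O(1)}$ with $P=O(K_0M^{0.22})$, and integers $\Gamma_{i\alpha\beta}$ for $i\in[M]$ and $\alpha,\beta\in[P]$, with the following property. From any $K_0$ vectors $v_x\in\R^M$ we can compute in time $M^{O(1)}$ matrices $L,R\in\R^{P\times K_0}$ such that, for all vectors $u_x,w_x$ and all $i$,
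\begin{equation}\label{eq:merge}
 \sum_xv_x[i]\;u_x\otimes w_x=\sum_{\alpha,\beta}\Gamma_{i\alpha\beta}\Big(\sum_xL_{\alpha x}u_x\Big)\otimes\Big(\sum_xR_{\beta x}w_x\Big).
\end{equation}
\end{lemma}
\begin{proof}
Put $F=M^{q-1}$, and take $\Sigma\subseteq[F]$ from Lemma~\ref{lem:behrend}. Let $K_0=F|\Sigma|=\Omega(F^2M^{-0.02})$.

\emph{Step 1: from a diagonal sum to triangles.} We use the Ruzsa--Szemer\'edi construction~\cite{RS}, which also appears in~\cite{CIMY}. Identify $x$ with a pair $(f,\sigma)\in[F]\times\Sigma$ and set
\[
 A_{f+\sigma,\,f}=u_x,\qquad B_{i,\,f+\sigma,\,f+2\sigma}=v_x[i],\qquad Z_{f+2\sigma,\,f}=w_x.
\]
All other entries $A_{e,f}$, $B_{i,e,e'}$ and $Z_{e',f}$ with $e,e'\in[3F]$ and $f\in[F]$ are zero. If these three entries are nonzero, then $e-f$, $e'-e$ and $(e'-f)/2$ lie in $\Sigma$. They are therefore equal, and the three entries come from the same $x$. So the left side of~\eqref{eq:merge} is
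\[
 S_i=\sum_{e',f}U_{e'}(i,f)\otimes Z_{e',f},\qquad\text{where}\quad U_{e'}(i,f)=\sum_eB_{i,e,e'}A_{e,f}.
\]

\emph{Step 2: a group action.} View $(i,f)$ as a binary array with $m$ rows and $q$ columns. The first column holds the bits of $i$, and the other columns hold the bits of $f$. An element $g$ of the code $G$ from Observation~\ref{obs:code} acts by shifting row $k$ cyclically by $g_k$, for every $k$.

Since $q$ is prime, a nonzero $g$ fixes an array only if all shifted rows are constant. So it fixes $MF\cdot2^{-(q-1)|g|}\le F$ arrays. By Burnside's lemma, there are at most $MF/|G|+F\le2F$ orbits. Now write
\begin{equation}\label{eq:orbit}
 S_i=\sum_{e',f}\Big(\sum_{g\in G}U_{e'}(g\cdot(i,f))\Big)\otimes Z_{e',f}\;-\;\sum_{g\ne0}\;\sum_{e',f}U_{e'}(g\cdot(i,f))\otimes Z_{e',f}.
\end{equation}

\emph{Step 3: the first sum.} The vector in parentheses depends only on $e'$ and on the orbit of $(i,f)$. Over all $i$, the first sum thus uses at most $6F^2$ different left factors, and $3F^2$ right factors $Z_{e',f}$.

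\emph{Step 4: the second sum.} Fix $g\ne0$ and write $g\cdot(i,f)=(i',f')$. Let $i_1$ be the $|g|$ bits of $i$ that leave the first column, and let $f_1$ be the $|g|$ bits of $f$ that enter it. Let $i_0$ and $f_0$ be the remaining bits of $i$ and $f$. Then $i'$ depends only on $(i_0,f_1)$, and $f'$ depends only on $(i_1,f_0)$. Therefore
\[
 \sum_{e',f}U_{e'}(i',f')\otimes Z_{e',f}
 =\sum_{e,f_0}A_{e,\,f'(i_1,f_0)}\otimes\Big(\sum_{e',f_1}B_{i'(i_0,f_1),\,e,\,e'}\;Z_{e',\,(f_0,f_1)}\Big).
\]
The left factors are among the $3F^2$ vectors $A_{e,f}$. The right factor depends only on $(g,e,i_0,f_0)$. Over all $g$ and $i$, the number of right factors is at most
\[
 \sum_{g\ne0}3F\cdot\frac{M}{2^{|g|}}\cdot\frac{F}{2^{|g|}}\le3qF^2M^2\cdot4^{-0.9m}=O(F^2M^{0.2}).
\]

Altogether, \eqref{eq:orbit} uses lists of at most $P=O(F^2M^{0.2})$ left factors and $P$ right factors, which we pad with zeros. The left factors are linear combinations of the $u_x$, and the right factors are linear combinations of the $w_x$. Their coefficients are constants or explicit sums of entries of the $v_x$, and they form $L$ and $R$. The signed number of times that a pair of factors occurs in $S_i$ depends only on indices, and it defines $\Gamma_{i\alpha\beta}$.
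\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Split the triples into blocks of size $K_0$, padding with zeros. For each block compute $L$ and $R$, and then the vectors
\[
 y_\alpha=\sum_xL_{\alpha x}u_x,\qquad z_\beta=\sum_xR_{\beta x}w_x.
\]
These are two matrix products of format at most $P\times P\times M^p$. Choose $\delta>0$ with $P^\delta=O(M^{0.03})$. Then choose $p$ so large that Lemma~\ref{lem:thin} applies and that computing $L,R$ takes time $O(M^p)$. A block now costs $O(PM^{p+0.03})$.

Next, for all pairs $(\alpha,\beta)$ at once, sum $y_\alpha\otimes z_\beta$ over the blocks. This is a single product of format $PM^p\times Q\times PM^p$, where $Q$ is the number of blocks. Choose $\delta'>0$ with $(PM^p)^{\delta'}=O(M^{0.03})$. After adding $M^{O(1)}$ zero blocks, Lemma~\ref{lem:thin} applies with $\delta'$. The cost is again $O(PM^{p+0.03})$ per block.

Since $\Gamma$ is the same for all blocks, we apply it only once, to these sums. This takes time $M^{O(1)}$, and by~\eqref{eq:merge} it yields the answer. The total time is $O((K/K_0)PM^{p+0.03})+M^{O(1)}=O(KM^{p+1/4}+M^C)$.
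\end{proof}

\subsection{Partitioning space}
Take $p,C$ from Lemma~\ref{lem:moment}. We may assume $C\ge2p+2$. Put
\[
 s=\Big\lfloor\frac{d}{2p+9/8}\Big\rfloor,\qquad D=(2p+1)s,\qquad \mu=\lceil n^{1/(24C)}\rceil,\qquad r=\big\lceil\sqrt{n/\mu}\,\big\rceil.
\]
For all large $d$ and $n$ we have $s/8\le d-D\le s/4$ and $\mu\le n^{1/3}\le r$. Also $n\le r^2\mu$.

We subdivide the bounding box of the input, one axis at a time. A \emph{cell of depth $j$} restricts the first $j$ coordinates to open intervals $I_1,\dots,I_j$. The cell \emph{clips} a box in direction $i\le j$ if an endpoint of the $i$-th side of the box lies in $I_i$. The \emph{degree} of a box is the number of directions in which it is clipped. A cell of depth $j-1$ is split into children by cutting axis $j$ at the following endpoints of $j$-th sides, where each list is sorted:
\begin{enumerate}
\item every $(r\mu)$-th endpoint among all boxes;
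\item every $\mu$-th endpoint among the boxes of degree $1$ if $j\le D$, and all their endpoints if $j>D$;
\item all endpoints of the boxes of degree $2$.
\end{enumerate}
The cells of depth $d$ are the \emph{leaves}.

\begin{lemma}\label{lem:partition}
In every cell, no box has degree above $2$, and at most $d\mu$ boxes have degree $2$. Below depth $D$, the set of boxes of degree $2$ does not change. There are $O(r^D)$ cells of depth $D$ and $O(r^d\mu^{d-D})$ leaves.
\end{lemma}
\begin{proof}
Pass from a cell to a child. By rule 1, at most $r\mu$ boxes go from degree $0$ to degree $1$. By rule 2, at most $\mu$ boxes go from degree $1$ to degree $2$, and none do if $j>D$. By rule 3, no box reaches degree $3$. So a cell has at most $dr\mu$ boxes of degree $1$ and $d\mu$ boxes of degree $2$. Consequently it has $O(r)$ children if $j\le D$, and $O(r\mu)$ children otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
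It suffices to compute the total uncovered volume of the leaves. Consider a leaf $I_1\times\dots\times I_d$. A box that meets the leaf spans it in every direction in which it is not clipped. If a box of degree $0$ meets the leaf, then the leaf is covered and we discard it.

Otherwise, let $F_i\subseteq I_i$ be what remains after removing the $i$-th sides of all boxes that have degree $1$, meet the leaf, and are clipped in direction $i$. The uncovered part of the leaf is $F_1\times\dots\times F_d$ minus the boxes of degree $2$.

The boxes of degree $2$ are determined by the ancestor of depth $D$, and they are clipped only in directions $i\le D$. Their endpoints split each such $I_i$ into at most $\nu=2d\mu+1$ subintervals, and thus split $I_1\times\dots\times I_D$ into a grid. Let $a_i\in\R^\nu$ list the measures of $F_i$ in these subintervals, padded with zeros. Call a box of degree $2$ \emph{active} if it spans the leaf in all directions $i>D$. Let $H\in\{0,1\}^{\nu\times\dots\times\nu}$ indicate the grid boxes that lie in the projection of no active box. The uncovered volume of the leaf is
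\begin{equation}\label{eq:leaf}
 \big\langle H,\ \xi\,a_1\otimes\dots\otimes a_D\big\rangle,\qquad\text{where}\quad\xi=\prod_{i>D}\Vol(F_i).
\end{equation}
The vectors $a_i$ and the number $\xi$ can be computed in time $O(n\log n)$.

The tensor $H$ depends only on the ancestor of depth $D$ and on the positions of $I_{D+1},\dots,I_d$ among the $O(\mu)$ endpoints of the boxes of degree $2$. Sort the leaves into groups according to this information. There are $O(r^D\mu^{d-D})$ groups.

Let $M=\Theta(\mu^s)$ be the least power of two that is at least $\nu^s$. For each leaf $x$, define
\[
 u_x=\xi\,a_1\otimes\dots\otimes a_{ps},\qquad v_x=a_{ps+1}\otimes\dots\otimes a_{ps+s},\qquad w_x=a_{ps+s+1}\otimes\dots\otimes a_D.
\]
After padding, their dimensions are $M^p$, $M$ and $M^p$. For each group, compute $\sum_xu_x\otimes v_x\otimes w_x$ by Lemma~\ref{lem:moment} and take the inner product with $H$. By~\eqref{eq:leaf}, this is the uncovered volume of the group.

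It remains to bound the time. Building $H$ takes $O(\mu\nu^D)=O(M^C)$ time. So we pay $O(M^C)$ per group and $O(n\log n+M^{p+1/4})$ per leaf, which also covers the construction of the partition. We have
\[
 M^C=O(n^{s/24})=O(r^{d-D}),
\]
so the cost of the groups is dominated by our bound on the number of leaves. For large $d$ we also have $n\log n=O(M^p)$. Since $s(p+1/4)=D/2-s/4$ and $r^d=O((n/\mu)^{d/2})$, the total time is
\[
 O\big(r^d\mu^{d-D}\cdot\mu^{D/2-s/4}\big)=O\big(n^{d/2}\mu^{(d-D)/2-s/4}\big)=O\big(n^{d/2}\mu^{-s/8}\big).
\]
Finally, $s\ge d/(2p+2)$ for large $d$. The theorem follows with $\gamma=1/(192\,C(2p+2))$.
\end{proof}

\end{document}
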